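\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainTheorem}{Theorem}
\newtheorem{mainCorollary}[mainTheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Dih}{Dih}

\begin{document}

\title[Vacuum Black Holes with Connected Sum Horizons]{Static Vacuum Black Holes with Connected Sum Horizons in Five and Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

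\begin{abstract}
For every $k$ we prove the existence of a regular static vacuum black hole in 5 dimensions, asymptotic to $\R^{3,1}\times S^1$, whose horizon is the connected sum of $k$ copies of $S^1\times S^2$. Hence every orientable 3-manifold permitted by the Galloway-Schoen theorem is finitely covered by a vacuum horizon. In each dimension $D\geq 5$, and with any number of Kaluza-Klein circles between $1$ and $D-4$, we realize the horizons $\#k(S^2\times S^{D-4})$. For $D=6$ these exhaust the permitted simply connected spin topologies up to homeomorphism. We also show that for $D\geq 6$ there are asymptotically Kaluza-Klein vacuum black holes whose only Killing field is the time translation. These results follow from a surgery theorem for complete Ricci-flat manifolds, which can be iterated.
\end{abstract}
\maketitle

\section{Introduction}

In 4 dimensions, the horizon of a stationary black hole has spherical cross-sections \cite{Hawking}. In higher dimensions, the theorem of Galloway-Schoen \cite{GS,Galloway} requires only that a cross-section carry a metric of positive scalar curvature. An orientable horizon in 5 dimensions is thus a connected sum of spherical space forms and copies of $S^1\times S^2$. Hollands-Holland-Ishibashi \cite{HHI} shortened this list in the asymptotically flat vacuum case, but connected sums of arbitrary length remain on it. It is a basic problem to decide which of these manifolds actually occur; see the discussion in \cite{KR}.

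Most of what is known about this problem concerns $D$-dimensional solutions with symmetry group $\R\times U(1)^{D-3}$. This class contains the black ring \cite{ERring}, as well as the static configurations of black holes and Kaluza-Klein bubbles found by Emparan-Reall, Elvang-Horowitz, and Elvang-Harmark-Obers \cite{ERWeyl,EH,EHO}. Kakkat-Khuri-Rainone-Weinstein \cite{KKRW} solved the reduced vacuum equations for all admissible rod data with nondegenerate horizons, with the aim of enlarging the range of available topologies, although their solutions may have conical singularities. Khuri-Rainone \cite{KR} then obtained regular solutions with any lens space horizon in the presence of Kaluza-Klein matter. However, this amount of symmetry forces each horizon to be the product of a torus with $S^3$, $S^1\times S^2$, or a lens space \cite{HY}, so that no nontrivial connected sum can be reached in this way. With less symmetry, products of spheres have been obtained at a formal level in higher dimensions by the blackfold method \cite{EHNO}. To our knowledge, no stationary vacuum black hole in 5 dimensions with a non-prime horizon has previously been found.

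The purpose of this paper is to show that such black holes exist, with the standard Kaluza-Klein asymptotics and with arbitrarily many summands. They are static, have a connected nondegenerate horizon, and are free of singularities, conical or otherwise. It follows that the Galloway-Schoen theorem is sharp up to finite covers in 5-dimensional vacuum gravity. We do not realize general spherical space form summands, and our solutions are not asymptotically flat. The latter is unavoidable for static solutions, in view of the uniqueness theorem of \cite{GIS}.

The idea is as follows. A black string wrapped on a short circle has horizon $S^2\times S^1$. Witten's bubble of nothing \cite{Witten} is a vacuum solution in which such a circle closes off smoothly, at a scale comparable to its length. Although the bubble expands, it is invariant under boosts, and near a bifurcate horizon the static Killing field is approximately a boost. A small bubble centered at a point of $S^2$ can therefore remain at rest outside of the black string. Its effect on the horizon is a surgery along the circle over that point. If $k+1$ bubbles are placed at the vertices of a regular polygon on the equator, then the forces between them cancel, and the horizon becomes $\#k(S^1\times S^2)$. Configurations with one bubble, or two antipodal ones, are axisymmetric and are known explicitly \cite{ERWeyl,EH,EHO}. They are the closest precursors of the present work.

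We carry out this construction in Riemannian signature, where it is a gluing problem for Ricci-flat metrics with a collapsing circle. The general scheme is a familiar one. Riemannian black hole metrics were used to close off circles in Anderson's Dehn filling of hyperbolic manifolds \cite{Anderson}, and ALF spaces were glued along a collapsing circle fibration by Foscolo \cite{Foscolo}. We work in the Bianchi gauge of \cite{Biquard}. Since no special holonomy is available, the kernel of the Lichnerowicz operator on the bubble must be determined directly. We also show that the nondegeneracy needed for the gluing is inherited by the new metric, so that the procedure may be repeated. This is the source of the results in higher dimensions.

Section \ref{sec:main} fixes terminology and states the theorems. The linearized equations on the bubble are treated in Section \ref{sec:bubble}. An approximate solution is written down in Section \ref{sec:model}, and is corrected to an exact one in Section \ref{sec:estimates}. In Section \ref{sec:topology} we pass to Lorentzian signature and identify the topology, and Section \ref{sec:symmetry} is devoted to solutions without spatial symmetry.

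\section{Background and Main Results}\label{sec:main}

Let $d\geq 3$ and let $T$ be a flat torus, possibly a point. The Euclidean coordinate on $\R^d\times T$ is denoted by $x$, and the flat product metric by $g_E$. We write $u=O_\infty(|x|^{-\beta})$ if $\partial^l u=O(|x|^{-\beta-l})$ for all $l\geq0$. A Riemannian manifold is \emph{asymptotic to $\R^d\times T$} if the complement of a compact set is identified with $\{|x|>R_0\}\times T$, and the metric there is $g_E+O_\infty(|x|^{2-d})$.

By a \emph{regular static vacuum black hole asymptotic to $\R^{d,1}\times T$} we mean a Ricci-flat spacetime
\begin{equation}\label{static}
\left(\R\times\operatorname{int}\Sigma,\ -N^2dt^2+\gamma\right)
\end{equation}
with the following properties. The time slice $(\Sigma,\gamma)$ is a smooth connected manifold with nonempty compact boundary $H$, and is asymptotic to $\R^d\times T$. The lapse $N$ is positive in the interior, vanishes on $H$, and satisfies $N=1+O_\infty(|x|^{2-d})$. Finally, the metric extends analytically through a bifurcate Killing horizon with bifurcation surface $H$. We call $H$ the \emph{horizon}, and \eqref{static} the \emph{domain of outer communication}. The latter is globally hyperbolic, since $N^{-2}\gamma$ is complete. An empty connected sum is understood to be a sphere.

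\begin{mainTheorem}\label{main:5d}
For every $k\geq 0$ there is a regular static vacuum black hole asymptotic to $\R^{3,1}\times S^1$, whose horizon is diffeomorphic to $\#k(S^1\times S^2)$.
\end{mainTheorem}

This is the case $d=3$, $n=1$ of the next result, in which $\natural$ denotes the boundary connected sum.

\begin{mainTheorem}\label{main:alld}
Let $d\geq3$, $n\geq1$, $k\geq0$, and $D=d+n+1$, and let $T$ be a flat torus of dimension $n-1$. For every sufficiently short circle $S^1$ there is a regular static vacuum black hole of dimension $D$, asymptotic to $\R^{d,1}\times T\times S^1$, whose horizon is diffeomorphic to
\begin{equation}
\#k\,(S^2\times S^{D-4}).
\end{equation}
If $n=1$ and $k\geq1$, the time slice is diffeomorphic to the complement of an interior circle in $\natural k\,(S^2\times B^{D-3})$.
\end{mainTheorem}

In the last statement, if the circle is restored and the horizon is filled in with a second copy of $\natural k(S^2\times B^{D-3})$, then the result is $\#k(S^2\times S^{D-3})$. For $D=5,6$, each spin connected sum in the table of \cite[Theorem 3]{KKRW} is therefore a compactified domain of outer communication of a regular vacuum solution with connected horizon. We also obtain the following partial converses to the Galloway-Schoen theorem.

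\begin{mainCorollary}\label{main:converse}
Let $Y$ be a closed connected orientable manifold which admits a metric of positive scalar curvature. Consider the horizons of regular static vacuum black holes asymptotic to the product of $\R^{3,1}$ with a flat torus.
\begin{enumerate}[(a)]
\item If $\dim Y=3$, then a finite cover of $Y$ is diffeomorphic to such a horizon. If moreover $\pi_1(Y)$ is torsion free, then so is $Y$ itself.
\item If $\dim Y=4$, and $Y$ is simply connected and spin, then $Y$ is homeomorphic to such a horizon.
\item If $\dim Y=5$, and $Y$ is simply connected and spin with torsion free homology, then $Y$ is diffeomorphic to such a horizon.
\end{enumerate}
\end{mainCorollary}

An analytic, nondegenerate, rotating vacuum black hole has an axial Killing field \cite{HIW}, and a static asymptotically flat one is spherically symmetric \cite{GIS}. Black holes with a single Killing field have been found numerically in the presence of a scalar field and a negative cosmological constant \cite{DHS}. The next theorem shows that they exist in pure gravity with Kaluza-Klein asymptotics.

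\begin{mainTheorem}\label{main:nosym}
For every $D\geq6$ there is a regular static vacuum black hole asymptotic to $\R^{D-3,1}\times T^2$, with finitely many spherical horizon components, whose only Killing fields are the constant multiples of $\partial_t$.
\end{mainTheorem}

We now describe the Riemannian result on which these theorems rest. The Lichnerowicz operator is $\Delta_Lh=\nabla^*\nabla h-2\mathring{R}h+\Ric\circ h+h\circ\Ric$, while $\Delta=\dv\nabla$ on functions.

\begin{definition}
A \emph{Kaluza-Klein $G$-manifold} is a complete connected Ricci-flat manifold $(X,g_X)$ asymptotic to some $\R^d\times T$, with an isometric action of a compact Lie group $G$ which preserves $g_E$ and $|x|$ on the end. It is \emph{nondegenerate} if every $G$-invariant symmetric 2-tensor $h$ with $\Delta_Lh=0$ that tends to zero at infinity vanishes. A nonempty finite $G$-invariant set $P\subset X$ is \emph{balanced} if, for each $p\in P$, the isotropy group $G_p$ fixes no nonzero vector in $T_pX$.
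\end{definition}

Let $m=\dim X\geq3$ and $\nu=m-2$. For small $\varepsilon>0$, let $S^1_\varepsilon$ be the circle of length $4\pi\varepsilon/\nu$ with arclength coordinate $\theta$, and set
\begin{equation}\label{surgery}
M_\varepsilon=\Big[\Big(X\setminus\bigcup_{p\in P}B_\varepsilon(p)\Big)\times S^1_\varepsilon\Big]\Big/\sim,
\end{equation}
where $\sim$ collapses the circle over each point of the spheres $\partial B_\varepsilon(p)$. This is the result of surgery on $X\times S^1$ along $P\times S^1$. If $r$ is the distance to $P$, then the smooth structure is fixed by taking $(\sqrt{r-\varepsilon},\nu\theta/2\varepsilon)$ as polar coordinates transverse to the collapsed set. The group $G\times O(2)$ acts on $M_\varepsilon$, the second factor through isometries of $S^1_\varepsilon$, and the projection $\pi\colon M_\varepsilon\to X$ is smooth.

\begin{mainTheorem}\label{main:surgery}
Let $(X,g_X)$ be a nondegenerate Kaluza-Klein $G$-manifold asymptotic to $\R^d\times T$, and let $P\subset X$ be balanced. For all sufficiently small $\varepsilon>0$ there is a Ricci-flat metric $g$ on $M_\varepsilon$ which makes it a nondegenerate Kaluza-Klein $(G\times O(2))$-manifold asymptotic to $\R^d\times T\times S^1_\varepsilon$. As $\varepsilon\to0$, the lifts of these metrics converge smoothly on compact subsets of $(X\setminus P)\times\R$ to $g_X+d\theta^2$.
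\end{mainTheorem}

\section{Static Perturbations of the Bubble}\label{sec:bubble}

Let $Bh=-\dv h+\frac12d\tr h$ be the Bianchi operator and let $\delta^*W=\frac12\Lie_Wg$, with vector fields and 1-forms identified by the metric. We recall from \cite[Chapter 1]{Besse} that
\begin{equation}\label{identities}
\Ric'(h)=\tfrac12\Delta_Lh-\delta^*Bh,\qquad B\Ric=0,\qquad 2B\delta^*W=\nabla^*\nabla W-\Ric(W).
\end{equation}
The following form of the maximum principle will be used several times.

\begin{lemma}\label{barrier}
Let $L=\nabla^*\nabla+\mathcal{R}$ act on tensors over a Riemannian manifold $\Omega$, possibly with boundary, where $\mathcal{R}$ has order zero and $|\mathcal{R}|\leq V$. Let $\rho>0$ be a smooth function and $U\subset\Omega$ an open set such that
\begin{equation}\label{super}
(\Delta+V)(\rho^{-1/2}+\eta)\leq-\tfrac1{10}\rho^{-5/2}\quad\text{on }U,\quad\text{for all }\eta\in[0,1].
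\end{equation}
If $u$ is $C^2$, vanishes on $\partial\Omega$, and tends to zero at infinity, then
\begin{equation}
\sup_\Omega\rho^{1/2}|u|\leq\max\Big\{10\sup_\Omega\rho^{5/2}|Lu|,\ \sup_{\Omega\setminus U}\rho^{1/2}|u|\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Assume that $u\not\equiv0$. For $\eta\in(0,1]$ the function $|u|/(\rho^{-1/2}+\eta)$ attains a maximum $\mu>0$ at an interior point. If this point is not in $U$, then $\mu$ is bounded by the second term. Otherwise, Kato's inequality gives at this point
\[
0\geq\Delta\big(|u|-\mu(\rho^{-1/2}+\eta)\big)\geq-|Lu|-\mu(\Delta+V)(\rho^{-1/2}+\eta)\geq-|Lu|+\tfrac{\mu}{10}\rho^{-5/2},
\]
and $\mu$ is bounded by the first term. Now let $\eta\to0$.
\end{proof}

\begin{lemma}\label{finite}
On a Kaluza-Klein $G$-manifold, the solutions of $\Delta_Lh=0$ which tend to zero at infinity, invariant or not, form a finite dimensional space. They satisfy $h=O_\infty(|x|^{-1/2})$.
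\end{lemma}

\begin{proof}
In a Euclidean space of dimension $c\geq3$ we have
\begin{equation}\label{flat}
\Delta r^{-1/2}=-\tfrac12\left(c-\tfrac52\right)r^{-5/2}\leq-\tfrac14r^{-5/2}.
\end{equation}
Take $\rho=|x|$ far out in the end. Since $|\Rm|=O(|x|^{-3})$, inequality \eqref{super} holds on $U=\{|x|>A\}$ for large $A$. Thus $\rho^{1/2}|h|$ is bounded by its supremum over a fixed compact set. Interior estimates then show that the unit ball of the solution space is compact. The derivative bounds follow from interior estimates on balls of radius $|x|/2$ in the universal cover of the end.
\end{proof}

The \emph{bubble} $\bS^{m+1}\cong\R^2\times S^{m-1}$, $m\geq3$, is the Riemannian Schwarzschild-Tangherlini manifold
\begin{equation}\label{bubble}
g=\gamma+N^2d\theta^2,\qquad\gamma=N^{-2}dr^2+r^2\sigma,\qquad N^2=1-r^{-\nu},
\end{equation}
where $\nu=m-2$, $r\geq1$, $\theta\in S^1_1$, and $\sigma$ is the unit round metric. It is Ricci-flat, is asymptotic to $\R^m\times S^1_1$, and is invariant under $O(m)\times O(2)$. For $m=4$ it is Witten's instanton. The next proposition is a version, in the Bianchi gauge, of the perturbative static uniqueness theorem of Ishibashi-Kodama \cite{IK}. We give a direct proof, using the conformal cylinder of Agostiniani-Mazzieri \cite{AM}.

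\begin{prop}\label{nondeg}
Let $\Gamma\subset O(m)$ be a closed subgroup which fixes no nonzero vector of $\R^m$. Then $\bS^{m+1}$ is a nondegenerate Kaluza-Klein $(\Gamma\times O(2))$-manifold.
\end{prop}

\begin{proof}
Let $h$ be an invariant solution of $\Delta_Lh=0$ which tends to zero, so that $h=O_\infty(r^{-1/2})$. Linearizing the Bianchi identity gives $B\Ric'(h)=0$, and hence $\nabla^*\nabla Bh=0$ by \eqref{identities}. The maximum principle yields $Bh=0$, and so $\Ric'(h)=0$. We will show that $h$ is a Lie derivative, and then that it vanishes.

\emph{Step 1: the conformal cylinder.} The fixed set of the reflection $\theta\mapsto-\theta$ is a cylinder $\R\times S^{m-1}$, on which rotation by $\pi$ acts as the reflection in $\{r=1\}$. The words even and odd will refer to the latter. For small $\lambda$, invariance under $O(2)$ implies that $g+\lambda h=\gamma_\lambda+N_\lambda^2d\theta^2$, where $\gamma_\lambda$ is a smooth even metric and $N_\lambda$ is a smooth odd function on this cylinder. Since $g+\lambda h$ is smooth and the period of $\theta$ is fixed, we have
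\begin{equation}\label{kappa}
|dN_\lambda|_{\gamma_\lambda}=\nu/2\quad\text{on }\{r=1\}.
\end{equation}
On any compact set, and for small $\lambda$, define
\begin{equation}
\hat\gamma_\lambda=(1-N_\lambda^2)^{2/\nu}\gamma_\lambda,\qquad N_\lambda=\tanh(\nu s_\lambda/2).
\end{equation}
At $\lambda=0$ this gives $\hat\gamma=ds^2+\sigma$ and $\cosh(\nu s)=2r^\nu-1$. By the conformal change formulas, the static equations $N\Ric_\gamma=\nabla^2N$ and $\Delta_\gamma N=0$ are equivalent for $s\neq0$ to
\begin{equation}\label{cyl}
\Delta s=0,\qquad\Ric_{\hat\gamma}=\nu\coth(\nu s)\nabla^2s+\nu\left(|ds|^2\hat\gamma-ds\otimes ds\right),
\end{equation}
where all operations are with respect to $\hat\gamma$. The family $(\hat\gamma_\lambda,s_\lambda)$ satisfies \eqref{cyl} to first order in $\lambda$. If a dot denotes the derivative at $\lambda=0$, then
\begin{equation}\label{dots}
\dot s=\tfrac2\nu r^\nu\dot N,\qquad\dot{\hat\gamma}=r^{-2}\dot\gamma-2N\dot s\,\hat\gamma.
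\end{equation}

Set $F=|ds|^2$. The Bochner formula and \eqref{cyl} give
\[
\Delta F-\nu\coth(\nu s)\langle dF,ds\rangle=2|\nabla^2s|^2.
\]
At $\lambda=0$ we have $F=1$ and $\nabla^2s=0$, and therefore
\begin{equation}\label{Fdot}
\Delta\dot F-\nu\coth(\nu s)\partial_s\dot F=0\quad\text{for }s>0.
\end{equation}
Now $\dot F=2\partial_s\dot s-\dot{\hat\gamma}(\partial_s,\partial_s)$ vanishes at $s=0$ by \eqref{kappa}, and is $O(r^{\nu-1/2})=o(\cosh\nu s)$ by \eqref{dots}. Since $\cosh(\nu s)$ also solves \eqref{Fdot}, the maximum principle gives $|\dot F|\leq\eta\cosh(\nu s)$ for every $\eta>0$. Hence $\dot F=0$.

\emph{Step 2: a change of gauge.} Define $Y=\dot s\,\partial_s+Y^\top$, where $Y^\top$ is tangent to the spheres, vanishes at $s=0$, and satisfies
\[
\sigma(\partial_sY^\top,Z)=\dot{\hat\gamma}(\partial_s,Z)-Z(\dot s)\quad\text{for all }Z\in TS^{m-1}.
\]
This vector field is smooth and invariant under $s\mapsto-s$. We have $\dot s-Y(s)=0$. Moreover, since $\dot F=0$, the tensor $\psi=\dot{\hat\gamma}-\Lie_Y\hat\gamma$ satisfies $\psi(\partial_s,\cdot)=0$. It may thus be regarded as a family of tensors on the sphere, namely
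\begin{equation}\label{psi}
\psi(s)=r^{-2}\dot\gamma|_{TS^{m-1}}-2N\dot s\,\sigma-\Lie_{Y^\top}\sigma.
\end{equation}
By diffeomorphism invariance, the pair $(ds^2+\sigma+\lambda\psi,\ s)$ solves \eqref{cyl} to first order. Let a prime on $\psi$ denote $\partial_s$. The first equation of \eqref{cyl}, and the mixed and tangential parts of the second, become
\begin{equation}\label{linear}
\tr\psi'=0,\qquad\dv\psi'-d\tr\psi'=0,\qquad\psi''+\nu\coth(\nu s)\psi'=2\mathcal{E}(\psi),
\end{equation}
where $\mathcal{E}(\psi)=\Ric'_\sigma(\psi)-\nu\psi$. In particular $\psi'$ is transverse traceless.

\emph{Step 3: $h$ is a Lie derivative.} Every symmetric 2-tensor on the sphere is the $L^2$-orthogonal sum of a transverse traceless tensor and one of the form $\phi\sigma+\Lie_Z\sigma$. The transverse traceless tensors have an orthonormal basis consisting of eigentensors $e$ with $\nabla^*\nabla e=\mu e$, $\mu\geq0$, and these satisfy $\Delta_Le=(\mu+2\nu+2)e$. By \eqref{identities} and \eqref{linear}, the coefficient $y(s)=\langle\psi(s),e\rangle_{L^2}$ solves
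\begin{equation}
(\sinh(\nu s)\,y')'=(\mu+2)\sinh(\nu s)\,y.
\end{equation}
It follows that $\sinh(\nu s)yy'$ is nondecreasing for $s\geq0$. It vanishes at $s=0$, so $y^2$ is nondecreasing as well. On the other hand, only the first term of \eqref{psi} contributes to $y$, which shows that $y\to0$ as $s\to\infty$. Hence $y=0$.

The transverse traceless part of $\psi$ therefore vanishes, and so $\psi'=0$. Thus $\psi=\phi\sigma+\Lie_Z\sigma$ with $\phi$ and $Z$ independent of $s$, and $\mathcal{E}(\phi\sigma)=\mathcal{E}(\psi)=0$. The trace of this equation is $\Delta_\sigma\phi=-(m-1)\phi$. Then $\phi$ is a first spherical harmonic, and $\phi\sigma=-\nabla^2\phi$ is also a Lie derivative. After adding an $s$-independent tangential field to $Y$, we obtain $(\dot{\hat\gamma},\dot s)=\Lie_Y(\hat\gamma,s)$, and consequently $(\dot\gamma,\dot N)=\Lie_Y(\gamma,N)$. Since $Y$ is smooth and reflection invariant, it extends to a smooth $O(2)$-invariant vector field on $\bS^{m+1}$, and $h=\Lie_Yg$.

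\emph{Step 4: $h$ vanishes.} Since $Bh=0$, we have $\nabla^*\nabla Y=0$. The tensor $\nabla^2Y$ is a universal linear expression in $\Rm\otimes Y$ and $\nabla\Lie_Yg$, so that
\begin{equation}\label{hessY}
|\nabla^2Y|\leq Cr^{-3}|Y|+Cr^{-3/2}.
\end{equation}
Let $a(t)=\sup_{r\leq t}|\nabla Y|$. Integration along radial geodesics gives $|Y|\leq C(1+ra(r))$, and then $a(t)\leq C+C\int_2^tr^{-2}a(r)\,dr$ for $t\geq2$. By Gronwall's inequality $a$ is bounded. In the Cartesian coordinates $x$ of the end, \eqref{hessY} now gives $\partial^2Y=O(r^{-3/2})$. Thus $\partial Y$ converges to a constant matrix at the rate $r^{-1/2}$, and this matrix is skew because $h\to0$. We subtract the corresponding rotational Killing field and average over $\Gamma$. This does not change $\Lie_Yg$, and we may therefore assume that $Y$ is $\Gamma$-invariant with $\partial^lY=O(r^{1/2-l})$ for $l\leq2$.

The equation $\nabla^*\nabla Y=0$ then shows that the Euclidean Laplacian of each component of $Y$ is $O(r^{-5/2})$. Cut off the component so that it is defined on $\R^m$, and subtract the Newtonian potential of its Laplacian, which is $O(r^{-1/2})$. What remains is an entire harmonic function of sublinear growth, that is, a constant. Hence $Y$ converges at infinity to a vector of $\R^m$. This vector is fixed by $\Gamma$, and so is zero. The maximum principle now gives $Y=0$.
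\end{proof}

\section{The Model Metric}\label{sec:model}

In this section and the next, $X$ and $P$ are as in Theorem \ref{main:surgery}. Constants are independent of $\varepsilon$ unless stated otherwise, and invariance refers to $G\times O(2)$.

Fix a small $r_0>0$, such that the balls $B_{3r_0}(p)$ are disjoint normal coordinate neighborhoods. Let $\chi(r)$ be a cut-off function equal to 1 for $r\leq r_0$ and to 0 for $r\geq2r_0$. The \emph{model metric} on $M_\varepsilon$ is
\begin{equation}\label{model}
g_\varepsilon=\pi^*g_X+(f^{-1}-1)dr^2+f\,d\theta^2,\qquad f=1-\chi(r)(\varepsilon/r)^\nu.
\end{equation}
It is invariant, and agrees with $g_X+d\theta^2$ for $r\geq2r_0$. In normal coordinates at $p$, write $g_X$ as the Euclidean metric plus a smooth tensor $b=O(r^2)$. For $r\leq r_0$ the metric $g_\varepsilon$ is then the sum of $\pi^*b$ and the bubble metric \eqref{bubble}, scaled to have radius $\varepsilon$. In particular $g_\varepsilon$ is smooth. Furthermore, near $p$ the metrics $\varepsilon^{-2}g_\varepsilon$ converge smoothly on compact sets to $\bS^{m+1}$, on which $G_p$ acts through its isotropy representation.

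Choose a smooth $G$-invariant function $\rho$ on $X\setminus P$ which equals $r$ for $r\leq2r_0$, equals $|x|$ far out in the end, and is at least $2r_0$ elsewhere. We regard it as a function on $M_\varepsilon$, where $\rho\geq\varepsilon$. From now on $L$ denotes either $\Delta_L$ on symmetric 2-tensors or $\nabla^*\nabla$ on 1-forms, taken with respect to $g_\varepsilon$. In both cases the term of order zero is bounded by $V=C|\Rm|$.

\begin{lemma}\label{modellemma}
For small $\varepsilon$ and all $l\geq0$, the model metric satisfies
\begin{equation}\label{curv}
|\nabla^l\Rm|\leq C_l\rho^{-2-l},\qquad|\nabla^l\Ric|\leq C_l\,\varepsilon\rho^{-2-l},
\end{equation}
and $\Ric$ is supported in $\{r\leq2r_0\}$. Moreover, there is a constant $A$ such that \eqref{super} holds on
\begin{equation}
U=\{A\varepsilon<r<A^{-1}\}\cup\{|x|>A\}.
\end{equation}
\end{lemma}

\begin{proof}
On $\{r\leq4\varepsilon\}$ the metric $\varepsilon^{-2}g_\varepsilon$ differs from the bubble by $O(\varepsilon^2)$ in every $C^l$ norm. On $\{r_0\leq r\leq2r_0\}$ the metric $g_\varepsilon$ differs from $g_X+d\theta^2$ by $O(\varepsilon^\nu)$. Thus \eqref{curv} holds in these regions, and it is clear for $r\geq2r_0$.

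Consider next $\{t\leq r\leq2t\}$, where $2\varepsilon\leq t\leq r_0/2$. After unwrapping the circle and dividing lengths by $t$, the metric takes the form $e+b+q$ on the product of a fixed annulus with $\R$. Here $e$ is flat, $b=O(t^2)$ and $q=O((\varepsilon/t)^\nu)$ in every $C^l$ norm, and both $e+b$ and $e+q$ are Ricci-flat. Therefore
\[
\Ric(e+b+q)=\int_0^1\!\!\int_0^1\partial_\lambda\partial_\mu\Ric(e+\lambda b+\mu q)\,d\lambda\,d\mu=O\big(t^2(\varepsilon/t)^\nu\big)=O(\varepsilon)
\]
in every $C^l$ norm. Scaling back completes the proof of \eqref{curv}.

The same description shows that on $\{A\varepsilon<r<A^{-1}\}$ the rescaled metrics are within $C/A$ of $e$ in $C^2$. Since $\eta\leq\rho^{-1/2}$ there, \eqref{super} follows from \eqref{flat} when $A$ is large. The end is handled as in Lemma \ref{finite}.
\end{proof}

By \eqref{curv} and the bound $|\nabla\rho|\leq C$, there is a constant $c>0$ with the following property. For each $y\in M_\varepsilon$, the map $v\mapsto\exp_y(c\rho(y)v)$ is a local diffeomorphism on the unit ball of $T_yM_\varepsilon$, and the pull-back of $\rho(y)^{-2}g_\varepsilon$ is uniformly equivalent to the Euclidean metric, with uniform bounds on all derivatives. These maps need not be injective. For a covariant $j$-tensor $u$, let $u_y$ be the pull-back of $\rho(y)^{-j}u$. Given a weight function $\omega>0$, define
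\begin{equation}
\|u\|_{C^{l,\alpha}_\omega}=\sup_{y\in M_\varepsilon}\omega(y)^{-1}\|u_y\|_{C^{l,\alpha}},
\end{equation}
where $\alpha\in(0,1)$ is fixed. We will use the weights $w$ and $\rho^{-2}w$, where
\begin{equation}
w=(\varepsilon/\rho)^{1/2}\leq1.
\end{equation}
Schauder estimates hold in these norms with constants independent of $\varepsilon$. Since $w\geq(\varepsilon/2r_0)^{1/2}$ on the support of the Ricci tensor, Lemma \ref{modellemma} gives
\begin{equation}\label{error}
\|\Ric(g_\varepsilon)\|_{C^{l,\alpha}_{\rho^{-2}w}}\leq C_l\,\varepsilon^{1/2}.
\end{equation}

\section{Weighted Estimates and Existence}\label{sec:estimates}

\begin{prop}\label{inverse}
For small $\varepsilon$, the operator $L\colon C^{2,\alpha}_w\to C^{0,\alpha}_{\rho^{-2}w}$ is an isomorphism between the subspaces of invariant tensors, and its inverse is bounded independently of $\varepsilon$.
\end{prop}

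\begin{proof}
For $R\in[\varepsilon^{-1},\infty]$ let $\Omega_R=M_\varepsilon\setminus\{|x|>R\}$. We claim that for small $\varepsilon$
\begin{equation}\label{apriori}
\sup_{\Omega_R}\rho^{1/2}|u|\leq C\sup_{\Omega_R}\rho^{5/2}|Lu|,
\end{equation}
with $C$ independent of $R$, for all invariant $u\in C^{2,\alpha}_w(\Omega_R)$ vanishing on $\partial\Omega_R$. If not, there are sequences $\varepsilon_i\to0$, $R_i$, and $u_i$ for which the left-hand side equals 1 and $\sup\rho^{5/2}|Lu_i|\to0$. By Lemmas \ref{barrier} and \ref{modellemma}, for large $i$ there is a point $y_i\notin U$ at which $\rho^{1/2}|u_i|=1$. After passing to a subsequence, one of the following two cases occurs. In each of them, interior $W^{2,q}$ estimates provide a further subsequence which converges locally in $C^1$.

Suppose first that $\pi(y_i)$ is within distance $A\varepsilon_i$ of a fixed $p\in P$. Divide lengths by $\varepsilon_i$, and multiply $u_i$ by the constant which preserves the normalization. In the limit we obtain a nonzero $(G_p\times O(2))$-invariant tensor $u$ on $\bS^{m+1}$, with $Lu=0$ and $|u|\leq r^{-1/2}$. For 1-forms this contradicts the maximum principle. For 2-tensors it contradicts Proposition \ref{nondeg}, because $P$ is balanced.

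Suppose next that $\pi(y_i)$ remains in a compact subset of $X\setminus P$. Unwrap the circle. In the limit we obtain a nonzero tensor $u$ on $(X\setminus P)\times\R$, with $Lu=0$ for the product metric and $|u|\leq\rho^{-1/2}$. It is independent of $\theta$, and is invariant under $G$ and $\theta\mapsto-\theta$. The singularities along $P$ are removable. Indeed, cutting off a test tensor in the region $t\leq r\leq2t$ produces an error $O(t^{m-5/2})$ in the weak form of the equation, which tends to zero with $t$ since $m\geq3$. Thus $u$ is a distributional solution on $X\times\R$, and is smooth. If $u$ is a 1-form, then it vanishes by the maximum principle. Otherwise $u=u_X+\phi\,d\theta^2$, where $\Delta_Lu_X=0$ and $\Delta\phi=0$ on $X$. Then $\phi=0$ by the maximum principle, and $u_X=0$ because $X$ is nondegenerate. This contradiction proves \eqref{apriori}.

The case $R=\infty$, together with Schauder estimates, gives injectivity and the uniform bound. For finite $R$, the Dirichlet problem for $L$ on invariant tensors is a compact perturbation of that for $\nabla^*\nabla$, and so has index zero. By \eqref{apriori} it is uniquely solvable. Letting $R\to\infty$, and again using \eqref{apriori} and Schauder estimates, we obtain surjectivity.
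\end{proof}

\begin{proof}[Proof of Theorem \ref{main:surgery}]
We first solve the gauged equation
\begin{equation}\label{gauged}
\Ric(g_\varepsilon+h)+\delta^*_{g_\varepsilon+h}B_{g_\varepsilon}h=0
\end{equation}
for an invariant tensor $h$. By \eqref{identities}, it has the form $\Ric(g_\varepsilon)+\frac12\Delta_Lh+Q(h)=0$, where $Q$ vanishes to second order at $h=0$. Working in the charts of Section \ref{sec:model} and using $w^2\leq w$, we find that
\begin{equation}
\|Q(h_1)-Q(h_2)\|_{C^{0,\alpha}_{\rho^{-2}w}}\leq C\big(\|h_1\|_{C^{2,\alpha}_w}+\|h_2\|_{C^{2,\alpha}_w}\big)\|h_1-h_2\|_{C^{2,\alpha}_w}
\end{equation}
on a ball whose radius is independent of $\varepsilon$. In view of \eqref{error} and Proposition \ref{inverse}, the map $h\mapsto-2\Delta_L^{-1}(\Ric(g_\varepsilon)+Q(h))$ is a contraction of a ball of radius $C\varepsilon^{1/2}$ when $\varepsilon$ is small. Let $h$ be the fixed point, and set $g=g_\varepsilon+h$. Equation \eqref{gauged} is quasilinear, with principal part close to $\frac12\nabla^*\nabla$. Elliptic regularity and \eqref{error} then show that $h$ is smooth, with
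\begin{equation}\label{small}
\|h\|_{C^{l,\alpha}_w}\leq C_l\,\varepsilon^{1/2}\quad\text{for all }l.
\end{equation}
This implies the convergence asserted in the theorem.

Next let $W=B_{g_\varepsilon}h$, which is an invariant element of $C^{2,\alpha}_w$. Applying $B_g$ to \eqref{gauged} gives $(\nabla_g^*\nabla_g-\Ric_g)W=0$. By \eqref{curv} and \eqref{small}, this operator differs from $\nabla_{g_\varepsilon}^*\nabla_{g_\varepsilon}$ by $O(\varepsilon^{1/2})$ as a map $C^{2,\alpha}_w\to C^{0,\alpha}_{\rho^{-2}w}$. Proposition \ref{inverse} shows that it is injective on invariant 1-forms for small $\varepsilon$. Hence $W=0$, and $g$ is Ricci-flat. In the same way, the Lichnerowicz operator of $g$ is injective on the invariant tensors in $C^{2,\alpha}_w$.

It remains to improve the decay of $h$; here $\varepsilon$ is fixed, and constants may depend on it. Suppose that $h=O_\infty(|x|^{-\beta})$ with $0<\beta<d-2$, as is the case for $\beta=\frac12$. Decreasing $\beta$ slightly if necessary, we may assume that $2\beta\neq d-2$. On the end $g_\varepsilon$ is Ricci-flat, and is flat up to $O_\infty(|x|^{2-d})$. By \eqref{gauged}, the flat Laplacian of each component of $h$ is therefore $O_\infty(|x|^{-2-2\beta})$. Apply the maximum principle, with the barrier $|x|^{-2\beta}$ if $2\beta<d-2$, and with $|x|^{2-d}-|x|^{-2\beta}$ if $2\beta>d-2$. Together with interior estimates, this improves the exponent to $\min\{2\beta,d-2\}$. After finitely many steps we reach $h=O_\infty(|x|^{2-d})$.

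Thus $(M_\varepsilon,g)$ is a Kaluza-Klein $(G\times O(2))$-manifold. By Lemma \ref{finite}, any element in the kernel of its Lichnerowicz operator which tends to zero lies in $C^{2,\alpha}_w$. The injectivity established above then shows that it is nondegenerate.
\end{proof}

\section{Topology of the Horizon and the Domain of Outer Communication}\label{sec:topology}

We begin by recording when a circle may be used as imaginary time.

\begin{definition}
An isometric action of $O(2)$ on a manifold $M$ is \emph{static} if there is a smooth equivariant map $\zeta\colon M\to\R^2$, having $0$ as a regular value, such that each $y\in M$ has the same isotropy group as $\zeta(y)$. Its \emph{bolt} is the fixed set $H=\zeta^{-1}(0)$, and its \emph{slice} is $\Sigma=\zeta^{-1}([0,\infty)\times\{0\})$.
\end{definition}

The action of the new factor $O(2)$ on the manifold \eqref{surgery} is static, with bolt $\bigcup_p\partial B_\varepsilon(p)$. To see this take $\zeta=\sqrt{f}\,e^{i\nu\theta/2\varepsilon}$, with $f$ as in \eqref{model}. Moreover, suppose that a subgroup $O(2)\subset G$ acts statically on $X$, with map $\zeta$ and bolt $H$ containing $P$. Then its action on $M_\varepsilon$ is static, with map $\zeta\circ\pi$ and bolt $\pi^{-1}(H)$. Only the regularity of the value $0$ over $\partial B_\varepsilon(p)$ needs comment. It holds because the invariant field $\nabla r$ is tangent to $H$, so that the normal planes of $H$ are tangent to $\partial B_\varepsilon(p)$.

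\begin{lemma}\label{wick}
Let $(M,g)$ be a complete connected Ricci-flat manifold asymptotic to $\R^d\times T\times S^1$. Suppose that it has a static $O(2)$-action with nonempty bolt $H$, which on the end is the standard action on the last factor. Then its slice $\Sigma$ is the time slice of a regular static vacuum black hole asymptotic to $\R^{d,1}\times T$, with horizon $H$.
\end{lemma}

\begin{proof}
Let $\tau$ be the parameter of the circle action, normalized to be arclength at infinity, and let $2\pi/\kappa$ be its period. The action identifies $M\setminus H$ with $\operatorname{int}\Sigma\times S^1$. Since $\Sigma$ is fixed pointwise by a reflection, it is totally geodesic and $g=\gamma+N^2d\tau^2$. The equations $\Ric=0$ for this metric and for $\gamma-N^2dt^2$ are the same, and the required asymptotics are inherited from $g$.

Einstein metrics are analytic \cite[Theorem 5.26]{Besse}. In Fermi coordinates about $H$, invariance and smoothness therefore give
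\[
g=ds^2+\gamma_s+\kappa^2s^2(1+s^2q)\,d\tau^2,
\]
where the metrics $\gamma_s$ on $H$ and the function $q$ are analytic in $s^2$ and along $H$. Put $y^0=s\sinh\kappa t$ and $y^1=s\cosh\kappa t$, so that $s^2=(y^1)^2-(y^0)^2$. Then
\begin{equation}
\gamma-N^2dt^2=-(dy^0)^2+(dy^1)^2+\gamma_s-q\,(y^1dy^0-y^0dy^1)^2.
\end{equation}
This extends analytically to a neighborhood of $\{y^0=\pm y^1\}$, which is a bifurcate Killing horizon with surface gravity $\kappa$.
\end{proof}

Below, $\Dih_j\subset O(2)$ denotes the dihedral group of order $2j$ which contains the reflection in the first coordinate axis.

\begin{proof}[Proof of Theorems \ref{main:5d} and \ref{main:alld}]
The product of $\R^d$ with a flat torus is nondegenerate for any group, by the maximum principle. If $k=0$, apply Theorem \ref{main:surgery} to $\R^d\times T\times S^1$, with $G=\{\pm1\}$ and $P$ the origin. Lemma \ref{wick} then gives a black hole with horizon $S^{D-2}$. This is a small localized black hole, of the kind studied by formal expansions in \cite{Harmark,GK}.

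Now let $k\geq1$. Write $X_0=\R^2\times(\R^{d-2}\times T)$, and let $G_0=\Dih_{k+1}\times\{\pm1\}$ act on the two factors respectively. The origin is balanced. Applying Theorem \ref{main:surgery} with a fixed small parameter $\varepsilon_1$, we obtain a nondegenerate Kaluza-Klein $G_1$-manifold $X_1$ of dimension $D-1$, where $G_1=G_0\times O(2)$. Denote the coordinate on the new circle by $\tau$. The bolt of the $\tau$-action is the sphere $H_1=\partial B_{\varepsilon_1}(0)\cong S^{D-3}$, on which $G_0$ acts linearly.

Let $P\subset H_1$ be the orbit of the point $(\varepsilon_1,0)$ in the $\R^2$ factor. It consists of $k+1$ equally spaced points on a great circle. For $p\in P$, consider the product of the reflection in $\Dih_{k+1}$ which fixes $p$, the element $-1$, and the half turn of the $\tau$-circle. This isometry acts on $T_pX_1$ as minus the identity, and so $P$ is balanced. A second application of Theorem \ref{main:surgery} gives, for all small $\varepsilon$, a Ricci-flat manifold $X_2$ of dimension $D$. The $\tau$-action on $X_2$ is static, and Lemma \ref{wick} yields a regular static vacuum black hole asymptotic to $\R^{d,1}\times T\times S^1_\varepsilon$, with horizon $H=\pi^{-1}(H_1)$.

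Since $H_1$ is totally geodesic, $Z=H_1\setminus\bigcup_pB_\varepsilon(p)$ is a $(D-3)$-sphere with $k+1$ disjoint balls removed. In other words $Z\cong\natural k(S^{D-4}\times[0,1])$. It follows that
\begin{equation}
H\cong(Z\times S^1)\cup(\partial Z\times B^2)=\partial(Z\times B^2)\cong\partial\big(\natural k(S^{D-4}\times B^3)\big)=\#k(S^{D-4}\times S^2).
\end{equation}

Finally let $n=1$, so that $D=d+2$. The slice of $X_1$ is the exterior of a ball in $\R^d$, which becomes a closed ball $B^d$ when the point at infinity is added. The slice of $X_2$ is obtained from it by removing $k+1$ half-balls centered on the boundary, taking the product with $S^1$, and collapsing the circles over the resulting hemispheres. With the circle at infinity added, it is thus $B^d\times S^1$ with $k+1$ two-handles attached along circles $\{p\}\times S^1$, using the product framing. The first handle turns $B^d\times S^1$ into a ball $B^{d-1}\times B^2$. The remaining $k$ are attached along parallel circles $\{p\}\times\partial B^2$, again with the product framing. The result is $\natural k(S^2\times B^{d-1})$.
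\end{proof}

\begin{proof}[Proof of Corollary \ref{main:converse}]
We use Theorem \ref{main:alld} with $d=3$. In case $(a)$, $Y$ is a connected sum of spherical space forms and copies of $S^1\times S^2$ \cite{Perelman}. If $\pi_1(Y)$ is torsion free, it is therefore $\#k(S^1\times S^2)$ for some $k$. In general, the natural map from $\pi_1(Y)$ to the direct product of its finite free factors has torsion free kernel, and the preceding sentence applies to the associated finite cover. In case $(b)$, the signature of $Y$ vanishes by the Lichnerowicz theorem. The intersection form is even, hence is that of some $\#k(S^2\times S^2)$, and it determines the homeomorphism type \cite{Freedman}. In case $(c)$, $Y$ is diffeomorphic to some $\#k(S^2\times S^3)$ by \cite{Smale}.
\end{proof}

\section{Black Holes Without Spatial Symmetry}\label{sec:symmetry}

Each surgery creates one Killing field. The next lemma shows that it also destroys those which move the points of $P$.

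\begin{lemma}\label{killing}
In the setting of Theorem \ref{main:surgery}, let $\mathfrak{k}$ be the space of Killing fields of $X$ which vanish on $P$. For small $\varepsilon$, the space of Killing fields of $(M_\varepsilon,g)$ has dimension at most $1+\dim\mathfrak{k}$.
\end{lemma}

\begin{proof}
Recall that the 1-jet $(K,\nabla K)$ of a Killing field is parallel for a connection built from $\nabla$ and $\Rm$. Fix $y\in X\setminus P$, and measure Killing fields of $M_\varepsilon$ by their 1-jets at $(y,0)$. Since the lifted metrics converge smoothly, this norm controls all derivatives on compact subsets of $(X\setminus P)\times\R$, uniformly in $\varepsilon$. In particular the operator $K\mapsto[\partial_\theta,K]$ is uniformly bounded. It generates a representation of $S^1_\varepsilon$, so it is diagonalizable over $\mathbb{C}$ with eigenvalues in $(i\nu/2\varepsilon)\Z$. It must therefore vanish for small $\varepsilon$.

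Every Killing field then has the form $K+\phi\,\partial_\theta$, where $K$ is tangent to $X$, and both $K$ and $\phi$ are independent of $\theta$. The reflection $\theta\mapsto-\theta$ shows that the two terms are separately Killing, and this forces $\phi$ to be constant. If the lemma fails along a sequence $\varepsilon\to0$, then we may choose $1+\dim\mathfrak{k}$ Killing fields tangent to $X$ with orthonormal 1-jets. Along a subsequence they converge to linearly independent Killing fields of $X\setminus P$. These extend across $P$, since a parallel section for a smooth connection extends across an isolated point when $m\geq2$.

The flow of each $K$ commutes with the circle action. It thus preserves every component $\partial B_\varepsilon(p)$ of the fixed set, and also the $g$-distance to that component. By \eqref{model} and \eqref{small}, this distance converges to $r$ locally uniformly on $B_{r_0}(p)\setminus\{p\}$. The flows of the limiting fields therefore preserve $r$ near $p$, and so these fields vanish at $p$. We have found $1+\dim\mathfrak{k}$ independent elements of $\mathfrak{k}$, which is absurd.
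\end{proof}

\begin{proof}[Proof of Theorem \ref{main:nosym}]
Let $d=D-3$, and let $\Gamma=\{\pm1\}^d\subset O(d)$ be the diagonal subgroup. By Proposition \ref{nondeg}, $X_1=\bS^{d+1}$ is nondegenerate for $\Gamma\times O(2)$. Denote its circle coordinate by $\tau$. A Killing field of $X_1$ preserves $|\Rm|$, and is hence tangent to the bolt $S^{d-1}$. If it vanishes there, then its 1-jet is that of a multiple of $\partial_\tau$. The Killing algebra of $X_1$ is thus $\mathfrak{so}(d)\oplus\R\partial_\tau$.

The subset $\{\pm e_1,\dots,\pm e_{d-1}\}$ of the bolt is balanced, and only the multiples of $\partial_\tau$ vanish on it. Theorem \ref{main:surgery} and Lemma \ref{killing}, with a fixed small $\varepsilon$, give a manifold $X_2$ which is nondegenerate for $G_2=\Gamma\times O(2)\times O(2)$, and whose Killing fields are spanned by $\partial_\tau$ and $\partial_\theta$.

We now reduce $G_2$ to a finite group. By Lemma \ref{finite}, the decaying kernel of $\Delta_L$ on $X_2$ is a finite dimensional representation of $SO(2)\times SO(2)$. Choose an even integer $J>0$ which exceeds the absolute values of the components of all its weights. Any element of the kernel which is fixed by $\Z_J\times\Z_J$ is then fixed by the whole torus. It follows that $X_2$ is nondegenerate for
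\begin{equation}
G'=\Gamma\times\Dih_J\times\Dih_J.
\end{equation}

Let $p'\in X_2$ be the point over $e_d$ with $\theta=0$. Let $p''$ be the point over $\partial B_\varepsilon(e_1)$ which is reached from $e_1$ along the geodesic normal to the bolt in the direction $\tau=0$. These two points are fixed, respectively, by the elements
\[
\big(\diag(-1,\dots,-1,1),\ \text{half turn},\ \theta\mapsto-\theta\big),\qquad\big(\diag(1,-1,\dots,-1),\ \tau\mapsto-\tau,\ \text{half turn}\big)
\]
of $G'$, each of which acts as minus the identity on the corresponding tangent space. The finite set $P=G'p'\cup G'p''$ is therefore balanced. At $p'$ we have $\partial_\tau=0$ and $\partial_\theta\neq0$, while at $p''$ the reverse is true. Hence no nonzero Killing field of $X_2$ vanishes on $P$. Applying Theorem \ref{main:surgery} and Lemma \ref{killing} once more, we obtain a Ricci-flat manifold $X_3$ of dimension $D$ whose Killing fields are the multiples of the generator $\partial_\vartheta$ of the last circle. Lemma \ref{wick}, applied to this circle, gives a regular static vacuum black hole asymptotic to $\R^{d,1}\times T^2$, with one horizon component $S^{D-2}$ for each point of $P$.

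It remains to count Killing fields in Lorentzian signature, where they could depend on $t$. The surgery \eqref{surgery} satisfies $\pi_1(M_\varepsilon)\cong\pi_1(X)$, so $X_3$ is simply connected. By Nomizu's theorem \cite{Nomizu}, the Killing fields of a simply connected analytic Riemannian manifold are in linear bijection with the pairs $(v,E)$, consisting of a tangent vector and a skew endomorphism at a given point, which satisfy
\begin{equation}\label{jets}
\nabla_v\nabla^l\Rm+E\cdot\nabla^l\Rm=0\quad\text{for all }l\geq0.
\end{equation}
Choose this point in the interior of the slice. The substitution $\partial_t\mapsto i\partial_\vartheta$ identifies the complexified tangent spaces of the spacetime and of $X_3$, together with their metrics and all of the tensors $\nabla^l\Rm$. The solution space of \eqref{jets} is thus one dimensional in Lorentzian signature as well. A Killing field of the spacetime is determined by its 1-jet, which provides a solution of \eqref{jets}. It is therefore a multiple of $\partial_t$.
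\end{proof}

\end{document}
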